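\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,times}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\par\noindent {\bf #1:}}{\hfill$\Box$ \vspace{2 ex}}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Trace}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dens}{dens}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
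\def\EE{{\mathbb E}}
\def\PP{{\mathbf P}}
\def\TT{{\mathbf T}}
\def\cF{{\mathcal F}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}

\title{Tate--Shafarevich groups that occur with positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

The statistical theory of elliptic curves asks how the rank and the Tate--Shafarevich group $\Sha(E)$ vary as $E$ runs through all elliptic curves over $\Q$. Each such curve has a unique equation $y^2=x^3+ax+b$ in which $a$ and $b$ are integers and no prime $p$ satisfies both $p^4\mid a$ and $p^6\mid b$. One orders the curves by the height $H(E)=\max(4|a|^3,27b^2)$. At the prime $2$, the two invariants are combined in the Selmer group
\begin{equation}\label{shape}
\Sel_{2^\infty}(E)\cong(\Q_2/\Z_2)^r\oplus B .
\end{equation}
Here $r$ is an upper bound for the rank, and $B$ is the quotient of $\Sha(E)[2^\infty]$ by its divisible subgroup. By a theorem of Cassels \cite{Cas}, the finite group $B$ is {\it symplectic}, that is, it carries a perfect alternating pairing. Equivalently, it has the form $A\oplus A$. The heuristics of Delaunay \cite{Del}, Poonen--Rains \cite{PR}, and Bhargava--Kane--Lenstra--Poonen--Rains \cite{BKLPR} predict that the curves with $r\ge2$ have density zero, and that for $r\in\{0,1\}$ the group \eqref{shape} occurs with density
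\begin{equation}\label{law}
\PP\bigl((\Q_2/\Z_2)^r\oplus B\bigr)=\frac12\cdot\frac{|B|^{1-r}}{|\Sp(B)|}\prod_{i>r}(1-2^{1-2i}).
\end{equation}
In particular, every symplectic $2$-group should be $\Sha(E)[2^\infty]$ for a positive proportion of all elliptic curves. In this paper we prove this last prediction.

Previous results on the family of all curves rest on a few moments. Bhargava and Shankar found the average size of the $n$-Selmer group for $n\le5$, and showed that the average rank is less than $0.885$ (\cite{BS2}, \cite{BS345}). Bhargava, Shankar, and Swaminathan \cite{BSS} bounded the second moment for $n=2$. Together with the averages for $n=2$ and $4$, their bound implies that $\Sha(E)[2]\neq0$ for a positive proportion of curves. To our knowledge, no particular nontrivial group was known to occur as $\Sha(E)[2^\infty]$ for a positive proportion of curves, and it had not been excluded that $\Sha(E)$ has bounded order on a set of density one.

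Much more is known for the quadratic twists $E^d$ of a fixed curve. Smith \cite{Sm1} established the distribution \eqref{law} for these twists under mild hypotheses on $E$, and later showed for every $E$ that $r=0$ and $r=1$ each occur half the time \cite{Sm2}. (For other results on $\Sha$ in twist families, see \cite{BKLOS} and \cite{KY}.) But a twist family has density zero, and these theorems take $d$ to be large in terms of $E$. Since $H(E^d)=d^6H(E)$ for squarefree $d$ prime to the discriminant, one can reach a set of positive density by twisting only if $d$ remains {\it bounded} while $H(E)$ tends to infinity. The Chebotarev density theorem, on which Smith's method depends, says nothing about the primes dividing such a $d$.

We show that bounded twists nevertheless suffice. By a {\it congruence family} we mean a nonempty set of elliptic curves defined by a condition on $(a,b)$ modulo some integer. Such a family has positive density. Our main result (Theorem~\ref{main}) is that {\it for every $\delta>0$, every congruence family contains a congruence subfamily in which the distribution of $\Sel_{2^\infty}(E)$ is within $\delta$ of the conjectured distribution $\PP$}. It has the following consequences, for elliptic curves over $\Q$ ordered by height:
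\begin{enumerate}
\item for every finite abelian $2$-group $A$, a positive proportion of curves have rank $0$ and $\Sha(E)[2^\infty]\cong A\oplus A$, and a positive proportion have $\Sel_{2^\infty}(E)\cong\Q_2/\Z_2\oplus A\oplus A$;
\item for every $s\geq0$, a positive proportion of curves have $2$-Selmer rank $s$;
\item for every $\delta>0$, there is a congruence family in which the average rank is at most $1/2+\delta$.
\end{enumerate}
Here ``positive proportion'' refers to lower density. We do not prove \eqref{law} for the full family, and we give no explicit lower bound for the densities of our subfamilies.

The proof has two parts. The first is an algebraic and combinatorial statement about the twists of $E$ by products $p_1\cdots p_n$, where each $p_i$ runs over a finite set of primes. The $2$-Selmer group of such a twist is the kernel of a matrix of symbols attached to pairs of primes. We show that if these symbols are quasirandom, then {\it all} of the higher Selmer groups have the expected distribution. Nothing needs to be known about the fields that govern the higher Cassels--Tate pairings. The second part shows that the symbols are quasirandom for most $E$, when the sets of primes are fixed in advance. This requires counting classes in $H^1(\Q,E[2])$ that need not lie in the Selmer group of any twist, and need not come from binary quartic forms. We count them as orbits for the pure inner forms of $\SO(3)$, using the description of these orbits in \cite{BG} and \cite{BGW}.

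Several of our tools have appeared elsewhere. The use of product sets of twists, and the passage from one Selmer group to the next through a uniformly distributed pairing, are due to Smith \cite{Sm1}. The effect of one twisting prime on the $2$-Selmer group is taken from Mazur and Rubin \cite{MR}, and the resulting random walk from \cite{SD} and \cite{KMR}. Selmer groups are presented by matrices over group rings in \cite{MR2}, and are interpolated across finite sets of quadratic twists in \cite{OAI}. The equidistribution of $2$-Selmer elements at fixed primes is proved in \cite{BG2}, and orbits for general ternary forms are counted in \cite{BHS}.

The paper is arranged in the following way. Section~\ref{matrices} proves the theorem on random matrices, and uses no arithmetic. In Section~\ref{twists}, we show that Selmer groups of twists are the kernels of matrices of the required form. In Section~\ref{orbits}, we count orbits. These results are combined in Section~\ref{families}.

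\section{Kernels of random matrices}\label{matrices}

Throughout this section $k\ge1$ is fixed. We write $[n]=\{1,\ldots,n\}$ and use $\EE$ for an average. Two probability laws are {\it within $\delta$} of each other if their total variation distance is at most $\delta$.

\subsection{Weakly alternating matrices}\label{weak}

Let $M$ be an $n\times n$ matrix over $\Z/2^k$. For $1\le j\le k$, let $V_j(M)\subset\F_2^n$ be the reduction modulo $2$ of the group $K_j=\{x: Mx\equiv0 \bmod 2^j\}$, and let $\rho_j(M)$ be its dimension. By the Smith normal form, $\rho_j(M)$ is the number of cyclic factors of order at least $2^j$ in $\ker M$. Hence these dimensions determine the group $\ker M$.

We call $M$ {\it weakly alternating} if, for $0\le j<k$,
$$Mx\equiv0 \pmod{2^j}\quad\Longrightarrow\quad x^tMx\equiv0\pmod{2^{j+1}}.$$
The case $j=0$ says that $M$ is alternating modulo $2$.

\begin{lemma}\label{radical}
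If $M$ is weakly alternating and $1\le j<k$, then the formula $2^{-j}\,y^tMx \bmod 2$, for $x,y\in K_j$, defines an alternating form on $V_j(M)$ with radical $V_{j+1}(M)$.
\end{lemma}

\begin{proof}
The formula gives an alternating, hence symmetric, form on $K_j$. It depends on $y$ only modulo $2$, so the same is true of $x$. The vectors $2^{-j}Mx \bmod 2$ form a subspace $W\subset \F_2^n$, of dimension $n-\rho_{j+1}$ by the Smith normal form, and the radical is $V_j\cap W^\perp$. The radical contains $V_{j+1}$, which has the same dimension as $W^\perp$. So they are equal.
\end{proof}

Let $\PP_{n,k}$ be the law of the kernel of a uniformly random alternating $n\times n$ matrix over $\Z/2^k$, and let $\pi(\,\cdot\mid\rho)$ be the law of the corank of a uniformly random alternating form on $\F_2^\rho$. By Lemma~\ref{radical}, under $\PP_{n,k}$ the sequence $n,\rho_1,\ldots,\rho_k$ is a Markov chain with transition law $\pi$. It is shown in \cite[\S3]{BKLPR} that the torsion in the cokernel of a Haar-random alternating matrix over $\Z_2$, of large size $n\equiv r \pmod 2$ with $r\in\{0,1\}$, has the limiting law given by twice the right side of \eqref{law}. Thus
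\begin{equation}\label{limit}
\lim_{n\to\infty,\ n\equiv r\ (2)}\PP_{n,k}=\text{the law of $G[2^k]$, for $G$ drawn from $\PP$ and conditioned to have corank $r$.}
\end{equation}

We also need the {\it corank walk}, the Markov chain on the nonnegative integers that moves from $s$ to $s+1$ with probability $2^{-s}$, and to $s-1$ otherwise. From any starting point it reaches $0$ almost surely. The coranks $s_m$ of the leading $m\times m$ blocks of a uniformly random alternating matrix over $\F_2$ follow this walk, since the corank rises exactly when the new row annihilates the old kernel. A given nonzero vector lies in the kernel of the $m\times m$ block with probability $2^{1-m}$, so $\EE\,2^{s_m}<3$.

\subsection{Polynomials with divisible coefficients}

Let $Y$ be a finite set. A function $P:\F_2^Y\to\Z/2^k$ has a unique expansion $P=\sum_{K\subset Y}P_K\,x_K$, where $x_K=\prod_{j\in K}x_j$ is regarded as an element of $\{0,1\}$. We say that $P$ has {\it defect at most $d$} if $2^{|K|-d}$ divides $P_K$ whenever $|K|\ge d$. A product of functions of defects at most $d$ and $d'$ has defect at most $d+d'$.

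If $P$ has defect at most $2$, then $P \bmod 2$ is a polynomial of degree at most $2$. Its {\it polar form} is the alternating form $(h,h')\mapsto\partial_h\partial_{h'}P \bmod 2$, where $\partial_hP(x)=P(x+h)-P(x)$.

\begin{lemma}\label{bias}
For every $\delta>0$ there is a number $\rho=\rho(k,\delta)$ such that, if $P$ has defect at most $2$ and its polar form has rank greater than $\rho$, then $|\EE_x\exp(2\pi iP(x)/2^k)|<\delta$.
\end{lemma}

We use the following theorem of Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil}. Let $\Psi$ be a multilinear form in $s\ge2$ vector variables over $\F_2$ with $\EE(-1)^\Psi\ge\delta$. Then $\Psi$ is a sum of at most $R(s,\delta)$ products of two multilinear forms, the two factors involving complementary nonempty sets of the variables. The identity \eqref{diagonal} below is of a kind studied by Tao and Ziegler \cite{TZ}.

\medskip

\begin{proof}[Proof of Lemma~\ref{bias}]
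Lift the coefficients of $P$ to integers with the same divisibility. Since $2x_j=1-(-1)^{x_j}$, we have $4P=\sum_\ell n_\ell(-1)^{\ell(x)}$, where $\ell$ runs over the linear forms on $\F_2^Y$ and the $n_\ell$ are integers. The operator $\partial_h$ multiplies $(-1)^{\ell}$ by $-2$ if $\ell(h)=1$, and by $0$ otherwise. So for $s\geq2$,
$$\partial_{h_1}\cdots\partial_{h_s}P\equiv2^{s-2}\,\Psi_s(h_1,\ldots,h_s)\pmod{2^{s-1}},\qquad \Psi_s=\sum_\ell n_\ell\,\ell(h_1)\cdots\ell(h_s).$$
The forms $\Psi_s$ are multilinear over $\F_2$, the form $\Psi_2$ is the polar form, and
\begin{equation}\label{diagonal}
\Psi_{k+1}(h,\ldots,h,h')=\Psi_2(h,h').
\end{equation}

Suppose that the average in the lemma has absolute value at least $\delta$. After $k+1$ applications of the Cauchy--Schwarz inequality we get $\EE(-1)^{\Psi_{k+1}}\ge\delta^{2^{k+1}}$. So $\Psi_{k+1}$ is a sum of $R$ products, with $R$ bounded in terms of $k$ and $\delta$. In each product, take the factor that does not involve the last variable, and set all of its variables equal to $h$. This gives $R$ polynomials in $h$, of degree at most $k$ and without constant term. By \eqref{diagonal}, their common zeros lie in the radical of $\Psi_2$. By the Chevalley--Warning theorem, every subspace of dimension greater than $kR$ contains a nonzero common zero. Hence $\Psi_2$ has rank at most $kR$.
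\end{proof}

\subsection{Local lifts}

The matrices that arise from twisting will have entries of the form
\begin{equation}\label{local}
M_{ij}=\sum_{\{i,j\}\subset I\subset[n]}2^{\,|I\setminus\{i,j\}|}\;a_{ij}^I,
\end{equation}
where $a^I_{ij}\in\Z/2^k$ depends only on data attached to the indices in $I$. We first treat a model case. A {\it local lift} assigns to each alternating $n\times n$ matrix $\eps$ over $\F_2$ a weakly alternating matrix $M(\eps)\equiv\eps \pmod 2$ of the form \eqref{local}, in which each $a_{ij}^I$ is a function of the submatrix $\eps_{II}$.

\begin{proposition}\label{lift}
For every $\delta>0$ there is an $n_0$ such that, for every local lift of size $n\ge n_0$ and for uniformly random $\eps$, the law of $\ker M(\eps)$ is within $\delta$ of $\PP_{n,k}$.
\end{proposition}

For example, one can lift the entries above the diagonal to $0$ and $1$, and take $M$ to be alternating. This case is contained in the universality theorem of Nguyen and Wood \cite{NW}. In general the entries of $M$ are dependent, and the functions $a^I_{ij}$ may be chosen as unfavorably as one likes.

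\medskip

\begin{proof}[Proof of Proposition~\ref{lift}]
We take an integer $t$ that is large in terms of $k$ and $\delta$, then an integer $y$ that is large in terms of $t$, and then $n$ large in terms of both. We call a quantity {\it small} if these choices make it as small as we please, uniformly in the local lift.

\medskip\noindent{\it Step 1: Pairing the last indices.}
Color each set $K\subset[n-2t]$ with $2\le|K|\le k$ by the list of functions $a_{lm}^{K\cup\{c\}} \bmod 2$, where $l,m\in K$ and $c$ runs over the last $t$ indices. Here we identify $K\cup\{c\}$ with $[\,|K|+1]$ by preserving the order, so the number of colors is bounded in terms of $k$ and $t$. By Ramsey's theorem there is a set $Y\subset[n-2t]$ of size $2y$ on which the color of $K$ depends only on $|K|$. Each of the last $t$ indices $c$ then determines a list of functions, and the number $\kappa$ of possible lists depends only on $k$. We can therefore choose $t'\geq(t-\kappa)/2$ disjoint pairs $\{c,c'\}$ whose two members have the same list. We identify each pair with the vector $e_c+e_{c'}\in\F_2^n$. We also divide $Y$ into two sets $Y_1$ and $Y_2$ of size $y$. None of these choices depends on $\eps$.

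\medskip\noindent{\it Step 2: Passing to a matrix of bounded size.}
Let $U=[m]$, where $m$ is the least integer with $n-2t\le m\le n-t$ for which $\eps_{UU}$ is invertible. By the properties of the corank walk, such an $m$ exists except with small probability. Call the block $\eps_{UU}$ {\it good} if the $Y_1\times Y_2$ submatrix of its inverse has rank at least $y/2$. Inversion permutes the invertible alternating matrices of each size. So the probability that the block exists and is not good is at most $t+1$ times the probability that a uniform $y\times y$ matrix has rank less than $y/2$, and this is small.

We now condition on $U$ and on a good block $\eps_{UU}$. The remaining entries of $\eps$ are still uniform. Let $C$ be the complement of $U$, which contains all the pairs and has at most $2t$ elements, and put
$$N=M_{CC}-M_{CU}M_{UU}^{-1}M_{UC}.$$
For a vector $x$ indexed by $C$, the vector $\tilde x=(-M_{UU}^{-1}M_{UC}\,x,\ x)$ satisfies $M\tilde x=(0,Nx)$. It follows that $N$ is weakly alternating, and that projection to $C$ identifies $V_j(M)$ with $V_j(N)$.

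\medskip\noindent{\it Step 3: A Fourier estimate.}
Write $u\wedge v=uv^t+vu^t$ for vectors over $\F_2$. Let $1\le j<k$, and let $L$ be a $\Z/2^{j+1}$-valued linear form on $C\times C$ matrices that is odd on $\alpha\wedge\beta$, for two of our pairs $\alpha$ and $\beta$. We claim that $\EE\exp(2\pi iL(N)/2^{j+1})$ is small.

For $x=(x',x'')\in\F_2^{Y_1}\times\F_2^{Y_2}$, put
$$\eps(x)=\eps+x'\wedge\alpha+x''\wedge\beta .$$
These translations fix $\eps_{UU}$ and preserve the conditional law. So it suffices to fix $\eps$ and average over $x$. The coefficient of $x_K$ in $a^I_{lm}(\eps(x))$ vanishes unless $K\subset I$. It also vanishes if $K$ meets $Y_1$ and $I$ misses $\alpha$, or if $K$ meets $Y_2$ and $I$ misses $\beta$. By \eqref{local}, the entries of $M_{CC}$ thus have defect $0$, and those of $M_{CU}$ and $M_{UC}$ have defect at most $1$.

The entries $M_{lm}$ of $M_{UU}$ also have defect $0$. Indeed, let $K$ be nonempty. A set $I$ that contributes to the coefficient of $x_K$ contains $K$ and an index $c$ in one of the two pairs. Hence $|I\setminus\{l,m\}|\ge|K|$, unless $I=K\cup\{c\}$ and $l,m$ are distinct elements of $K$, in which case the exponent is $|K|-1$. If $|K|>k$, these exceptional terms are zero in $\Z/2^k$. If $|K|\le k$, then they occur only when $K$ lies in $Y_1$ or in $Y_2$, and there are two of them, one for each member $c$ of the corresponding pair. Modulo $2$, the coefficient of $x_K$ in $a^{K\cup\{c\}}_{lm}(\eps(x))$ is the sum of the values of this function over all $2^{|K|}$ choices of the entries joining $c$ to $K$, with $\eps_{KK}$ held fixed. By Step~1, the sum is the same for both members of the pair. So the two exceptional terms add up to a multiple of $2^{|K|}$.

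The matrix $M_{UU}^{-1}$ is a fixed positive power of $M_{UU}$, so its entries have defect $0$ as well. Therefore $L(N)$ has defect at most $2$. Modulo $2$, we have
$$L(N)\equiv (x')^t\,\eps_{UU}^{-1}\,x''+(\text{an affine function of }x),$$
because $\eps_{UU}^{-1}$ is alternating. The polar form has rank at least $y$, and the claim follows from Lemma~\ref{bias}, applied modulo $2^{j+1}$.

\medskip\noindent{\it Step 4: The Markov property.}
Let $\Theta$ be an independent, uniformly random element of the span of the matrices $\alpha\wedge\beta$. Compare the laws of $N$ and $N+2^j\Theta$ modulo $2^{j+1}$. At a linear form that is even on this span, their Fourier coefficients agree. At any other linear form, the first is small by Step~3 and the second is zero. The number of linear forms is bounded in terms of $k$ and $t$, while the bound in Step~3 tends to zero as $y$ grows. So the distance between the two laws is small.

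Adding $2^j\Theta$ preserves the weakly alternating property modulo $2^{j+1}$ and the spaces $V_1,\ldots,V_j$, and it adds the restriction of $\Theta$ to the form of Lemma~\ref{radical} on $V_j$. This restriction is a uniformly random alternating form, provided that the pairs span the dual of $V_j$. That holds unless some nonzero vector of $\ker\eps$ is orthogonal to all the pairs, an event whose unconditional probability is at most $2^{n-t'}2^{1-n}$. Now average over the good blocks. We find that the law of $(\rho_1,\ldots,\rho_{j+1})$ is at a small distance from the law obtained from that of $(\rho_1,\ldots,\rho_j)$ by drawing $\rho_{j+1}$ from $\pi(\,\cdot\mid\rho_j)$. Since $\rho_1$ has law $\pi(\,\cdot\mid n)$, the proposition follows by induction on $j$.
\end{proof}

\subsection{Matrices indexed by a product set}

Now let $S_1,\ldots,S_n$ be disjoint nonempty finite sets. Suppose that for each $\mathbf p=(p_1,\ldots,p_n)$ in their product we have a weakly alternating matrix $M(\mathbf p)$ of the form \eqref{local}, in which $a^I_{ij}$ is a function of $(p_l)_{l\in I}$. For $i<j$, the entry $M_{ij}\bmod2$ is then a function $\eps(p_i,p_j)$. We call this system of matrices {\it $\eta$-quasirandom} if, for all $i<j$,
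\begin{equation}\label{box}
\EE_{p,p'\in S_i}\Bigl(\EE_{q\in S_j}(-1)^{\eps(p,q)+\eps(p',q)}\Bigr)^2\le\eta .
\end{equation}

\begin{theorem}\label{grid}
For every $\delta>0$ there is an $n_0$ with the following property. For each $n\ge n_0$ there is an $\eta>0$ such that, for every $\eta$-quasirandom system of size $n$ and for uniformly random $\mathbf p$, the law of $\ker M(\mathbf p)$ is within $\delta$ of $\PP_{n,k}$.
\end{theorem}

We deduce this from Proposition~\ref{lift} by means of the Aldous--Hoover theorem \cite[Theorem~7.22]{Kal}. Consider random variables $X_{t_1\ldots t_s}$ with values in a finite set, indexed by the sequences of at most $n$ distinct positive integers, whose joint law is invariant under permutations of the integers. The theorem states that there are measurable functions $F_s$ such that this joint law is the law of the variables
$$F_s\bigl((\xi_{\{t_l\,:\,l\in J\}})_{J\subset[s]}\bigr),$$
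where the $\xi$'s, indexed by finite sets of integers, are independent and uniform on $[0,1]$.

\medskip

\begin{proof}[Proof of Theorem~\ref{grid}]
Take $n_0$ from Proposition~\ref{lift} with $\delta/2$ in place of $\delta$. Suppose that for some $n\ge n_0$ there is a sequence of counterexamples with $\eta\to0$. In each of them, draw independent uniform points $\mathbf p^{(1)},\mathbf p^{(2)},\ldots$ of the product set. Let $X_{t_1\ldots t_s}$ be the list of the values $a^I_{ij}(p^{(t_1)}_{i_1},\ldots,p^{(t_s)}_{i_s})$, for all $I=\{i_1<\cdots<i_s\}$ and all $i,j\in I$. These arrays are invariant in law under permutations. Pass to a subsequence along which their finite-dimensional laws converge, and apply the Aldous--Hoover theorem to the limit.

In the limit, read off $a^I_{ij}$ from $X_{i_1\ldots i_s}$, and define $M$ by \eqref{local}. The law of $M$ is the limit of the laws of $M(\mathbf p)$, so $M$ is almost surely weakly alternating. Each $a^I_{ij}$ is a function of the $\xi_J$ with $J\subset I$.

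For $i<j$, let $g(\xi_\emptyset,\xi_{\{i\}},\xi_{\{j\}})$ be the average of $(-1)^{M_{ij}}$ over $\xi_{\{i,j\}}$. The left side of \eqref{box} is the expectation of a product of four signs, read off from $X_{13}$, $X_{14}$, $X_{23}$, and $X_{24}$. In the limit we obtain
$$\int\Bigl(\int g(z,u,v)\,g(z,u',v)\,dv\Bigr)^2du\,du'\,dz=0 .$$
For almost every $z$, the integral operator with kernel $g(z,\cdot,\cdot)$ thus has zero product with its adjoint. So $g=0$ almost everywhere.

Condition on all the $\xi_J$ with $|J|\ne2$. Each variable $\xi_{\{i,j\}}$ now makes $M_{ij}$ even or odd with equal probability. We may therefore generate it by first drawing two values $\xi^0_{ij}$ and $\xi^1_{ij}$, from its conditional laws given these two events, and then selecting one of them with an independent uniform bit $\eps_{ij}$. Once all of the $\xi^0_{ij}$ and $\xi^1_{ij}$ are fixed, the function $\eps\mapsto M$ is almost surely a local lift. By Proposition~\ref{lift}, the law of $\ker M$ is within $\delta/2$ of $\PP_{n,k}$. This is a contradiction.
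\end{proof}

\section{Selmer groups of quadratic twists}\label{twists}

Let $E$ be an elliptic curve over $\Q$, with $2$-adic Tate module $\TT$ and minimal discriminant $\Delta$. If $\chi$ is the character of $\Q(\sqrt d)$, we identify $E^d[2^j]$ with $\TT\otimes(\Z/2^j)(\chi)$. In particular $E^d[2]=E[2]$.

Over a local field $K$, we call a class in $H^1(K,E[2^j])$ {\it Kummer} if its image in $H^1(K,E)$ is zero. If $\ell$ is an odd prime with $\ell^2\nmid\Delta$, then the N\'eron model has connected fiber at $\ell$. In this case the Kummer classes over $\Q_\ell$ are the unramified classes, and $H^1(\Q_\ell,E)$ injects into $H^1(K,E)$ for every unramified extension $K$ (see \cite[I.3.8]{Milne}).

\subsection{Local coordinates}\label{coordinates}

We call an odd prime $p$ of good reduction {\it simple} if $E(\Q_p)[2]$ has order $2$. For such a prime, choose in the Galois group of $\Q_p$ a generator $\tau$ of tame inertia, and a Frobenius element $\phi$ that fixes $\sqrt p$. Choose linear forms $\nu,\lambda:\TT\to\Z_2$ such that, modulo $2$, the form $\nu$ is nonzero on $E(\Q_p)[2]$ and the form $\lambda$ has kernel $(\phi-1)E[2]$. Then $\lambda\circ(\phi-1)=2\mu$ for a third linear form $\mu$. For a cocycle $c$ with values in a module $\TT\otimes X$, we define two elements of $X$ by
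$$u_p(c)=\nu(c(\tau)),\qquad w_p(c)=\lambda(c(\phi))+\mu(c(\tau)).$$
These definitions are functorial in $X$.

\begin{lemma}\label{coords}
Let $p$ be a simple prime.
\begin{enumerate}
\item[{\rm(a)}] If $d\in p\,\Q_p^{\times2}$, then a cocycle with values in $E^d[2^j]$ is Kummer over $\Q_p$ if and only if $w_p(c)=0$.
\item[{\rm(b)}] The map $(u_p,w_p)$ identifies $H^1(\Q_p,E[2])$ with $\F_2^2$. The Kummer classes for $E$ are those with $u_p=0$, and the local Tate pairing is $u_p(c)w_p(c')+w_p(c)u_p(c')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $E^d(\Q_p)\otimes\Q_2/\Z_2=0$, the cocycle is Kummer exactly when it becomes a coboundary in $E^d[2^\infty]$. It factors through the tame quotient. On $E^d[2^\infty]$, the element $\tau$ acts as $-1$ and $\phi$ acts as it does on $E[2^\infty]$. The relation $\phi\tau=\tau^p\phi$ therefore gives $2c(\phi)=-(\phi-1)c(\tau)$. Choose $e\in E^d[2^\infty]$ with $-2e=c(\tau)$. Then $z=c(\phi)-(\phi-1)e$ lies in $E[2]$, and $c$ is a coboundary if and only if $z\in(\phi-1)E[2]$, that is, if and only if $\lambda(z)=0$. But $\lambda(z)=\lambda(c(\phi))-2\mu(e)=w_p(c)$.

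(b) For a cocycle with values in $E[2]$, the element $c(\tau)$ is fixed by $\phi$. So $u_p(c)=0$ if and only if $c$ is unramified, and in that case $w_p(c)=0$ if and only if $c$ is a coboundary. As $H^1(\Q_p,E[2])$ has order $4$, the map is bijective. The two coordinate axes are the Kummer subgroups for $E$ and $E^p$, so they are isotropic for the Tate pairing. This determines the pairing, since it is perfect.
\end{proof}

Call a finite set $S$ of primes of good reduction {\it admissible} for $E$ if each of its members is congruent to $1$ modulo $8$, and is a square modulo every odd prime $\ell$ with $\ell^2\mid\Delta$. Mazur and Rubin \cite[Proposition~3.3 and Corollary~3.4]{MR} show that if $\{p\}$ is admissible and $p$ is simple, then
\begin{equation}\label{step}
\dim\Sel_2(E^p)=\dim\Sel_2(E)+\begin{cases}+1&\text{if $w_p$ vanishes on $\Sel_2(E)$,}\\-1&\text{otherwise.}\end{cases}
\end{equation}
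If $\{p\}$ is admissible and $E(\Q_p)[2]=0$, they show that the two dimensions are equal.

\subsection{The Selmer matrix}

In this subsection we suppose that $\Sel_2(E)=0$, and that $S$ is an admissible set of simple primes. Let $L_v\subset H^1(\Q_v,E[2])$ be the Kummer subgroup. By Poitou--Tate duality, the map
\begin{equation}\label{PT}
H^1(\Q,E[2])\longrightarrow\bigoplus_vH^1(\Q_v,E[2])/L_v
\end{equation}
is bijective, and every locally trivial class in $H^2(\Q,E[2])$ is zero. In particular, for each $p\in S$ there is a unique class $c_p\in H^1(\Q,E[2])$ that is Kummer away from $p$ and has $u_p(c_p)=1$.

\begin{proposition}\label{selmer}
Fix $k\ge1$. There are elements $A^J_{pq}\in\Z/2^k$, for $p,q\in S$ and $J\subset S$, with the following property. Let $I\subset S$ be a set of primes, any two of which are squares modulo each other, and let $d$ be their product. Then the $I\times I$ matrix $M$ with entries
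$$M_{pq}=\sum_{J\subset I}(-2)^{|J|}A^J_{pq}$$
is weakly alternating, satisfies $M_{pq}\equiv w_p(c_q)\pmod2$, and has kernel isomorphic to $\Sel_{2^k}(E^d)$.
\end{proposition}

For example, when $I=\{p,q\}$, the group $\Sel_2(E^{pq})$ has order $1$ or $4$ according as $w_p(c_q)$ is $1$ or $0$. The important point is that the elements $A^J_{pq}$ do not depend on $I$. We will never need to compute them.

\medskip

\begin{proof}[Proof of Proposition~\ref{selmer}]
Let $F=\Q(\sqrt p:p\in S)$, let $\Gamma=\Gal(F/\Q)$, and let $\Lambda=(\Z/2^k)[\Gamma]$. This is a finite local ring, which is injective as a module over itself. The annihilator of its maximal ideal is a copy of $\F_2$, generated by $2^{k-1}\sum_{\sigma\in\Gamma}\sigma$.

Since $E(\Q)[2]=0$, some element $\gamma$ of the absolute Galois group acts on $E[2]$ with order $3$. For a finite $\Lambda$-module $X$, the Galois module $\TT\otimes X$ is a successive extension of copies of $E[2]$, so $\gamma-1$ is invertible on it. Each class in $H^1(\Q,\TT\otimes X)$ thus contains a unique cocycle with $c(\gamma)=0$, and we identify the class with this cocycle. After fixing decomposition groups, we obtain $\Lambda$-linear maps $u_p,w_p:H^1(\Q,\TT\otimes X)\to X$ for $p\in S$, functorial in $X$.

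\medskip\noindent{\it Construction of the matrix.}
Over a completion of $F$, a cocycle with values in $\TT\otimes\Lambda$ is a collection of cocycles with values in $E[2^k]$, indexed by $\Gamma$. Let $Z\subset H^1(\Q,\TT\otimes\Lambda)$ be the $\Lambda$-submodule of classes for which all of these are Kummer, over the chosen completion of $F$ above each place $v\notin S$.

The map $(u_p)_{p\in S}:Z\to\Lambda^S$ is injective. Otherwise its kernel would contain a nonzero element killed by the maximal ideal, that is, a nonzero class $c\in H^1(\Q,E[2])$. This class is Kummer at the primes of $S$ by Lemma~\ref{coords}(b). A place $v\notin S$ either splits completely in $F$, or is an odd prime that is unramified in $F$ and has $v^2\nmid\Delta$. In both cases $c$ is Kummer over $\Q_v$, because it is so over the completion of $F$. Hence $c\in\Sel_2(E)=0$, a contradiction.

As $\Lambda$ is injective, each map $w_p:Z\to\Lambda$ extends to $\Lambda^S$. So there are elements $A_{pq}\in\Lambda$ with $w_p=\sum_qA_{pq}u_q$ on $Z$. Write
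$$A_{pq}=\sum_{J\subset S}A^J_{pq}\prod_{s\in J}(\sigma_s-1),$$
where $\sigma_s\in\Gamma$ changes the sign of $\sqrt s$ alone. If $\chi$ is the character of $\Q(\sqrt d)$, then $M_{pq}=\chi(A_{pq})$.

For $1\le j\le k$, let $R_j\subset H^1(\Q,E^d[2^j])$ be the group of classes that are Kummer outside $I$. The embedding $(\Z/2^j)(\chi)\to\Lambda$ that sends $1$ to $2^{k-j}\sum\chi(\sigma)\sigma$ maps $R_j$ into $Z$, and $u_q$ vanishes on $R_j$ for $q\in S\setminus I$. Writing $u=(u_p)_{p\in I}$ and $w=(w_p)_{p\in I}$, we conclude that
\begin{equation}\label{wMu}
u:R_j\to(\Z/2^j)^I\ \text{ is injective, and }\ w=Mu\ \text{ on }R_j .
\end{equation}
For $p\in I$ we have $d\in p\,\Q_p^{\times2}$. So by Lemma~\ref{coords}(a), the group $\Sel_{2^j}(E^d)$ is the kernel of $w$ on $R_j$.

\medskip\noindent{\it The kernel.}
We show by induction on $j$ that $u$ maps $R_j$ onto $(\Z/2^j)^I$. The case $j=k$ then identifies $\Sel_{2^k}(E^d)$ with $\ker M$. At a place $v\notin I$, the Kummer subgroup of $E^d$ in $H^1(\Q_v,E[2])$ is $L_v$, since either $d$ is a square in $\Q_v$ or both subgroups consist of the unramified classes. So $c_q\in R_1$ for $q\in I$. This settles the case $j=1$, and \eqref{wMu} gives $M_{pq}\equiv w_p(c_q) \pmod 2$.

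For the inductive step, consider the exact sequence
$$0\to E[2]\xrightarrow{\ \iota\ }E^d[2^{j+1}]\to E^d[2^j]\to0,$$
and let $a\in R_j$. At a place outside $I$, the class $a$ is Kummer, so it lifts to a local Kummer class. At $p\in I$ it also lifts locally, as we now check. The group $H^2(\Q_p,E[2])$ is dual to $E(\Q_p)[2]$, and the group $H^2(\Q_p,E^d[2^{j+1}])$ is dual to $E^d(\Q_p)[2^{j+1}]$. The latter has order $2$, because $\tau$ acts as $-1$, and so the map between the two $H^2$ is zero. Thus the classes that lift form a subgroup of index $2$ in $H^1(\Q_p,E^d[2^j])$, which has order $4$. This subgroup contains the Kummer classes and hence equals them. The local lift at $p$ therefore exists precisely when $w_p(a)=0$. For this reason we carry out the induction in the following restricted form, which is all that is needed:
\begin{equation}\label{claim}
\text{if $0\le j<k$ and $x\in(\Z/2^{j+1})^I$ satisfies $Mx\equiv0 \bmod 2^j$, then $x\in u(R_{j+1})$.}
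\end{equation}
The case $j=0$ has been proved. For $j\ge1$, induction gives $a\in R_j$ with $u(a)\equiv x \bmod 2^j$, and then $a\in\Sel_{2^j}(E^d)$ by \eqref{wMu}. So $a$ lifts to a Kummer class $\kappa_v$ at every place. The obstruction to lifting $a$ globally is then a locally trivial class in $H^2(\Q,E[2])$, and so vanishes. Let $c$ be a global lift, and write its localizations as
\begin{equation}\label{zv}
\kappa_v+\iota(z_v),\qquad z_v\in H^1(\Q_v,E[2]).
\end{equation}
We may take $z_v=0$ wherever $c$ is Kummer, which is the case at almost all places. By \eqref{PT}, we can change $c$ by the image of a class in $H^1(\Q,E[2])$ so that $z_v\in L_v$ for all $v\notin I$. Then $c\in R_{j+1}$ and $u(c)\equiv x \bmod 2^j$. Adding suitable classes $\iota(c_p)$ with $p\in I$, we obtain $u(c)=x$. This proves \eqref{claim}. The case $j=k-1$, together with \eqref{wMu}, shows that $u$ identifies $\Sel_{2^k}(E^d)$ with $\ker M$.

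\medskip\noindent{\it The alternating property.}
The sum of the local Tate pairings of $c_p$ and $c_q$ is zero, so $w_p(c_q)=w_q(c_p)$ by Lemma~\ref{coords}(b). By \eqref{step} we have $\Sel_2(E^p)\neq0$, so the case $I=\{p\}$ of what we have proved gives $w_p(c_p)=0$. Hence $M$ is alternating modulo $2$.

Now let $1\le j<k$, and let $x$, $a$, and $c$ be as in the proof of \eqref{claim}. Since $c\in R_{j+1}$, we may take $z_v=0$ in \eqref{zv} for $v\notin I$. For $p\in I$ we have $(Mx)_p=w_p(c)=2^jw_p(z_p)$. Let $b\in\Sel_2(E^d)$ be the image of $a$, so that $u_p(b)\equiv x_p$ and $w_p(b)=0$. As $a$ has the global lift $c$, the definition of the Cassels--Tate pairing through the Weil pairing (\cite[\S12.2]{PS}, \cite[I.6.9]{Milne}) reduces to a sum of local Tate pairings:
$$\langle a,b\rangle=\sum_v\langle z_v,b\rangle_v=\sum_{p\in I}w_p(z_p)\,u_p(b)=2^{-j}\,x^tMx \bmod 2 .$$
The image of $b$ in $\Sha(E^d)$ is $2^{j-1}$ times that of $a$, and the pairing is alternating \cite{Cas}. So $x^tMx\equiv0 \bmod 2^{j+1}$.
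\end{proof}

\section{Orbits for the pure inner forms of $\SO(3)$}\label{orbits}

In this section the primes are fixed and the curve varies. We show that for most curves, every nonzero class with restricted ramification is locally trivial at about half of a given large set of simple primes.

\subsection{Self-adjoint operators}

Let $K$ be a field of characteristic different from $2$, and let $E$ be the curve $y^2=f(x)$, where $f=x^3+ax+b$ is separable over $K$. Put $L=K[x]/(f)=K[\theta]$. Then $H^1(K,E[2])$ is the group $(L^\times/L^{\times2})_{N\equiv1}$ of classes with square norm. To such a class $\alpha$ one attaches the symmetric bilinear form
$$Q_\alpha(v,v')=\Tr(\alpha vv'/f'(\theta))$$
on $L$. By Euler's formula, $Q_\alpha(v,v')$ is the coefficient of $\theta^2$ in $\alpha vv'$. The form has determinant $-1$ modulo squares, and multiplication by $\theta$ is a self-adjoint operator.

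Conversely, let $Q$ be a ternary form of determinant $-1$ modulo squares, and let $T$ be a self-adjoint operator with characteristic polynomial $f$. Then $(Q,T)$ is isomorphic to $(Q_\alpha,\theta)$ for a unique class $\alpha$, and its automorphism group is $L^\times[2]$. (See \cite{BG}, and \cite[Proposition~1 and \S4.2]{BGW}.) Thus $H^1(K,E[2])$ is the union of the sets of orbits with invariant $f$, taken over all of the pure inner forms $\SO(Q)$ of the split group.

Suppose that $K=\F_q$ and that $f$ has exactly one root $\theta_0$ in $\F_q$. We define the {\it sign} $s_q(T)$ to be the quadratic character of $f'(\theta_0)Q(v,v)$, where $v$ is an eigenvector of $T$ for $\theta_0$. This is the quadratic character of the component of $\alpha$ in the factor $\F_q$ of $L$.

\begin{lemma}\label{finite}
Fix a ternary form $Q$ over $\F_q$ of determinant $-1$ modulo squares. For each separable $f$, there are $q^3-q$ self-adjoint operators with characteristic polynomial $f$. If $f$ has exactly one root in $\F_q$, then half of them have each sign.
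\end{lemma}

\begin{proof}
All such forms $Q$ are isomorphic, and their orthogonal groups have order $2(q^3-q)$. If $f$ has $e$ irreducible factors, there are $2^{e-1}$ classes $\alpha$, and each gives an orbit with stabilizer of order $2^e$. When $e=2$, the two orbits have opposite signs.
\end{proof}

\subsection{Square factors of the discriminant}

We measure sets of pairs $(a,b)\in\Z^2$ by their density with respect to the height. The number of pairs of height less than $X$ is asymptotic to a constant times $X^{5/6}$. A {\it separable condition} $\Omega$ at a finite set $S$ of primes $q\geq5$ requires $f \bmod q$ to lie in a given nonempty set $\Omega_q$ of separable cubics, for each $q\in S$. Its density is $\dens(\Omega)=\prod_q|\Omega_q|/q^2$.

Let $\cU_D$ be the set of pairs for which $f$ is irreducible and $\disc f$ is not divisible by the square of any integer greater than $D$. Let $\omega(D)$ be the upper density of its complement.

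\begin{lemma}\label{squares}
We have $\omega(D)\to0$ as $D\to\infty$. For every separable condition $\Omega$, the pairs that satisfy $\Omega$ and lie outside $\cU_D$ have upper density at most $\omega(D)\dens(\Omega)$.
\end{lemma}

\begin{proof}
We may ignore the pairs with $ab=0$ or with $f$ reducible, as they have density zero. Suppose that $\ell^2\mid4a^3+27b^2$ for a prime $\ell>Z\geq3$, so that $\ell\ll X^{1/2}$. If $\ell\mid a$, then $\ell\mid b$. If $\ell\nmid a$, then $b$ lies in at most two classes modulo $\ell^2$. So there are $O(X^{5/6}/\ell^2+X^{1/3})$ such pairs for each $\ell$. Summing over the primes $\ell$, we see that these pairs have upper density $O(1/Z)$. The first assertion follows, since for a fixed prime $\ell$ the density of the condition $\ell^e\mid\disc f$ tends to zero as $e$ grows.

Any other pair that satisfies $\Omega$ and lies outside $\cU_D$ has $n^2\mid\disc f$, for some $n>D$ whose prime factors are at most $Z$ and lie outside $S$. This last property is a congruence condition to a modulus prime to $S$, and it has density at most $\omega(D)$. We apply the Chinese remainder theorem and let $Z\to\infty$.
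\end{proof}

\subsection{Counting integral orbits}

Recall that for a class $c\in H^1(\Q,E[2])$ that is unramified at a simple prime $q$, we have $w_q(c)=0$ if and only if $c$ is trivial over $\Q_q$.

\begin{proposition}\label{count}
Let $D\ge3$, and let $\Sigma$ be a finite set of primes containing all primes up to $D$. There is a constant $C(D,\Sigma)$ with the following property. Let $\Omega$ be a separable condition at $S$, let $S'\subset S\setminus\Sigma$ be a nonempty set of primes at which $\Omega$ forces $f$ to have exactly one root, and let $\eta>0$. Consider the pairs in $\cU_D$ that satisfy $\Omega$, and for which some nonzero class $c\in H^1(\Q,E[2])$, unramified at all primes outside $\Sigma$, has
$$\bigl|\EE_{q\in S'}(-1)^{w_q(c)}\bigr|>\eta .$$
These pairs have upper density at most $C(D,\Sigma)\dens(\Omega)/(\eta^2|S'|)$.
\end{proposition}

\begin{proof}
Dropping the conditions at the primes of $\Sigma$ changes $\dens(\Omega)$ by a factor that is bounded in terms of $\Sigma$. So we may assume that $S$ and $\Sigma$ are disjoint. Let $\Z_\Sigma$ be the ring obtained from $\Z$ by inverting the primes of $\Sigma$.

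Let $f$ and $c$ be as in the statement, and let $\alpha\in L^\times$ represent $c$. Then $\alpha$ has even valuation at all primes not above $\Sigma$. So there is a fractional ideal $\mathfrak a$ of the maximal order $\mathcal O_L$ such that $\mathfrak b=\alpha\mathfrak a^2$ is a squarefree integral ideal supported above $\Sigma$. The index $i$ of $\Z[\theta]$ in $\mathcal O_L$ is at most $D$. On the lattice $\mathfrak a$, the form $Q_\alpha$ takes values in $i^{-1}\Z$ and has determinant $\pm N\mathfrak b/i^2$. There are finitely many classes of integral ternary forms of bounded nonzero determinant. So, in a suitable basis of $\mathfrak a$, the form $Q_\alpha$ belongs to a finite list of forms $Q$, which are unimodular over $\Z_\Sigma$ and depend only on $D$ and $\Sigma$. We fix one of these forms.

Multiplication by $\theta$ is now an element $T$ of the lattice $V$ of integer matrices that have trace zero and are self-adjoint for $Q$. This lattice has rank $5$, and for $q\notin\Sigma$ its reduction is the corresponding space over $\F_q$. For $q\in S'$, the algebra $L\otimes\Q_q$ is the product of $\Q_q$ and its unramified quadratic extension. An unramified class of square norm is trivial exactly when its component in $\Q_q$ is trivial. Hence $(-1)^{w_q(c)}=s_q(T)$. So $T$ lies in the set $\mathcal C\subset V$ of operators whose characteristic polynomials satisfy $\Omega$ and for which $|\EE_{q\in S'}s_q(T)|>\eta$. This set is defined by congruences modulo the primes of $S$, and these are invariant under conjugation by the orthogonal group of $Q$. By Lemma~\ref{finite}, the operators satisfying $\Omega$ have density at most $\dens(\Omega)$, and on them the signs are independent and uniform. Chebyshev's inequality gives
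$$\dens(\mathcal C)\le\dens(\Omega)/(\eta^2|S'|).$$
It remains to show that our operators $T$ have at most $(C_Q\dens(\mathcal C)+o(1))X^{5/6}$ characteristic polynomials of height less than $X$, where $C_Q$ depends only on $Q$ and $\Sigma$.

Suppose first that $Q$ is anisotropic over $\Q$. The eigenvalues of $T$ are $O(X^{1/6})$. Over $\R$, the space is an orthogonal sum of eigenlines and at most one plane. Such a plane can be identified with $\mathbb C$, so that the form is ${\rm Re}(vv')$ and $T$ is multiplication by an eigenvalue. So the matrix of $T$ has entries $O(X^{1/6})$ in some orthogonal basis of vectors of norm $\pm1$. Therefore $T$ is conjugate under ${\rm O}(Q)(\R)$ to a matrix with entries $O(X^{1/6})$. By Godement's criterion, ${\rm O}(Q)(\Z)$ is cocompact in ${\rm O}(Q)(\R)$, so the same is true under ${\rm O}(Q)(\Z)$. We obtain the bound by counting the points of $\mathcal C$ in a five-dimensional box of side $O(X^{1/6})$.

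Suppose next that $Q$ is isotropic. Over the principal ideal domain $\Z_\Sigma$ it splits off a hyperbolic plane, and in view of its determinant it is isomorphic to $2xz+y^2$. In these coordinates, put $v(s,t)=(s^2,2st,-2t^2)$, and attach to $T$ the binary quartic form
$$\Phi_T(s,t)=Q(v(s,t),Tv(s,t)).$$
Since $6$ is invertible in $\Z_\Sigma$, this is an isomorphism from $V\otimes\Z_\Sigma$ onto the module of binary quartic forms over $\Z_\Sigma$. Substitutions from $\GL_2(\Z)$ correspond to conjugations by elements of ${\rm O}(Q)(\Z_\Sigma)$, and the invariants $I$ and $J$ of $\Phi_T$ are fixed nonzero multiples of $a$ and $b$. After scaling by a unit of $\Z_\Sigma$, we may assume that $\Phi$ maps $V$ to integral forms.

For our operators, $\Phi_T$ is irreducible. Its roots are the base points of the pencil of conics spanned by $Q(v,v)$ and $Q(v,Tv)$, whose singular members correspond to the roots of $f$. A factorization into two quadratics would thus give a rational root of $f$. A rational root of $\Phi_T$ would give an element $v\in L^\times$ such that $\theta^2$ has coefficient zero in both $\alpha v^2$ and $\theta\alpha v^2$. Then $\alpha v^2$ would be a rational number of square norm, hence a square, and $c$ would be zero.

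By \cite[Theorems~2.1 and~2.11]{BS2}, the number of $\GL_2(\Z)$-classes of irreducible integral binary quartic forms with $\max(|I|^3,J^2/4)<X$, in an invariant set of density $\beta$ defined by finitely many congruences, is $(C_0\beta+o(1))X^{5/6}$ for an absolute constant $C_0$. We apply this with $\beta=\dens(\mathcal C)$.
\end{proof}

\section{Families of positive density}\label{families}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $\cF_0$ be a congruence family of elliptic curves over $\Q$, and let $\delta>0$. There is a congruence family $\cF\subset\cF_0$ such that, for all sufficiently large $X$, the law of $\Sel_{2^\infty}(E)$ over the curves $E\in\cF$ with $H(E)<X$ is within $\delta$ of the law $\PP$ defined in \eqref{law}.
\end{theorem}

We record the consequences first. Taking $\delta$ to be smaller than the mass \eqref{law} of a given group, we obtain the following.

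\begin{corollary}\label{positive}
Let $A$ be a finite abelian $2$-group, and let $r\in\{0,1\}$. In every congruence family, the curves with $\Sel_{2^\infty}(E)\cong(\Q_2/\Z_2)^r\oplus A\oplus A$ have positive lower density. In particular, a positive proportion of all elliptic curves over $\Q$ have rank $0$ and $\Sha(E)[2^\infty]\cong A\oplus A$.
\end{corollary}

Since $E(\Q)[2]=0$ on a set of density one, every nonnegative integer is the $2$-Selmer rank of a positive proportion of curves. The theorem also controls the average rank.

\begin{corollary}\label{rank}
For every $\delta>0$, every congruence family contains a congruence subfamily in which the curves of rank $0$ have lower density at least $1/2-\delta$, and the limsup of the average rank is at most $1/2+\delta$.
\end{corollary}

\begin{proof}
Apply the theorem with a small number $\delta'$. The rank is at most the corank $r$ in \eqref{shape}, and $r^2\le2|\Sel_2(E)|$. The average size of $\Sel_2(E)$ in any congruence family is $3$ \cite[Theorem~1.3]{BS2}. By the Cauchy--Schwarz inequality, the curves with $r\ge2$ contribute at most $\sqrt{6\delta'}+o(1)$ to the average of $r$. The other curves contribute at most $1/2+\delta'$.
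\end{proof}

The recent preprint \cite{OAI} gives a converse theorem at $2$: if $r\le1$, then the algebraic and analytic ranks of $E$ equal $r$, and $\Sha(E)$ is finite. We do not use it. Granting it, the curves with $r=1$ in Corollary~\ref{positive} have rank $1$ and $\Sha(E)[2^\infty]\cong A\oplus A$, and the rank conjecture of Birch and Swinnerton-Dyer holds for all but a proportion $\delta$ of the family $\cF$.

\medskip

\begin{proof}[Proof of Theorem~\ref{main}]
We assume that $\delta<1$. It suffices to obtain a distance $O(\delta)$ with an absolute implied constant. Let $\cF_0$ be defined modulo $m$, and let $\sigma>0$ be its density among all pairs $(a,b)$.

\medskip\noindent{\it Step 1: The constants.}
Choose $k$ so that the groups \eqref{shape} with $2^{k-1}B=0$ have total $\PP$-mass at least $1-\delta$. Choose $n_0$ as in Theorem~\ref{grid}, and so large that $\PP_{n,k}$ is within $\delta$ of the limit \eqref{limit} for all $n\geq n_0$. Choose $n_1\geq1$ so that the corank walk, started at any point up to $1+\log_2(3/\delta)$, reaches $0$ within $n_1$ steps with probability at least $1-\delta$. Put $N=n_0+n_1$. Choose $0<\eta\le\delta/n_1$ so that Theorem~\ref{grid} applies to $2\eta$-quasirandom systems of every size between $n_0$ and $N$. Finally, choose $D\ge\max(3,m)$ with $\omega(D)\le\delta\sigma$.

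\medskip\noindent{\it Step 2: The primes.}
We choose finite sets of primes $S_0,\ldots,S_N$ in turn. Let $\Sigma_i$ consist of the primes up to $D$ and the primes in $S_0,\ldots,S_{i-1}$. We require that
\begin{enumerate}
\item each prime in $S_i$ is congruent to $1$ modulo $8m\prod_{\ell\in\Sigma_i}\ell$;
\item the ratio of any two primes in $S_i$ is at most $(1+\delta)^{1/(N+1)}$;
\item $|S_0|=2$, and for $i\ge1$ the size $|S_i|$ exceeds both $1/\eta$ and $N\,C(D,\Sigma_i)/(\delta\sigma\eta^2)$.
\end{enumerate}
This is possible by the prime number theorem for arithmetic progressions. Let $S$ be the union of these sets. Let $\Omega$ be the condition that $f$ is irreducible modulo the smaller prime of $S_0$, and is separable with exactly one root modulo every other prime of $S$. The curves of $\cF_0$ that satisfy $\Omega$ form a congruence family $\mathcal B$, of density at least $\sigma\dens(\Omega)$.

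\medskip\noindent{\it Step 3: The family.}
Let $\mathcal D$ be the set of products $d=p_0p_1\cdots p_N$ with $p_i\in S_i$, and put
$$\cF=\{E^d: E\in\mathcal B,\ d\in\mathcal D\}.$$
The curve $E^d$ has coefficients $(d^2a,d^3b)$, and these are minimal because $d$ is squarefree and prime to $\disc f$. So $\cF$ is a congruence family, and it lies in $\cF_0$ since $d\equiv1 \bmod m$. The twist $E^d$ determines $d$, as the product of the primes of $S$ at which it has bad reduction. For each $d$, the number of $E\in\mathcal B$ with $H(E^d)<X$ is asymptotic to a fixed constant times $d^{-5}X^{5/6}$. Any two elements of $\mathcal D$ have ratio at most $1+\delta$. Hence, apart from a proportion $O(\delta)$, the curves in $\cF$ of height less than $X$ are exactly the twists $E^d$ with $E\in\mathcal B$, $H(E)<X/(\max\mathcal D)^6$, and $d\in\mathcal D$.

Call $E\in\mathcal B$ {\it regular} if it lies in $\cU_D$, has $|\Sel_2(E)|\le3/\delta$, and satisfies
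\begin{equation}\label{regular}
\bigl|\EE_{q\in S_i}(-1)^{w_q(c)}\bigr|\le\eta
\end{equation}
for $1\le i\le N$ and every nonzero class $c\in H^1(\Q,E[2])$ unramified outside $\Sigma_i$. Each of these three requirements fails on a set of upper density at most $\delta$ relative to $\mathcal B$, by Lemma~\ref{squares}, \cite[Theorem~1.3]{BS2}, and Proposition~\ref{count}, respectively. It therefore suffices to fix a regular curve $E$, and to show that the law of $\Sel_{2^\infty}(E^d)$, for uniformly random $d\in\mathcal D$, is within $O(\delta)$ of $\PP$.

\medskip\noindent{\it Step 4: Reaching a trivial $2$-Selmer group.}
Let $E_i$ be the twist of $E$ by $p_0\cdots p_i$, and let $s_i=\dim\Sel_2(E_i)$. A prime whose square divides the minimal discriminant of $E_i$ lies in $\Sigma_{i+1}$. So $S_{i+1}\cup\cdots\cup S_N$ is an admissible set of simple primes for $E_i$, and the classes in $\Sel_2(E_i)$ are unramified outside $\Sigma_{i+1}$. Similarly, $S_0$ is admissible for $E$. By the results recalled in \S\ref{coordinates}, the two choices of $p_0$ give values of $s_0$ that have opposite parity and are at most $1+\log_2(3/\delta)$.

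Given $p_0,\ldots,p_i$, formula \eqref{step} shows that $s_{i+1}=s_i\pm1$, and that the plus sign has probability
$$2^{-s_i}\sum_{c\in\Sel_2(E_i)}\EE_{q\in S_{i+1}}(-1)^{w_q(c)}.$$
By \eqref{regular}, this differs from $2^{-s_i}$ by at most $\eta$. So the first $n_1$ steps can be coupled with the corank walk, with failure probability at most $n_1\eta\le\delta$. With probability at least $1-2\delta$, there is thus a first index $t\le n_1$ with $s_t=0$. We have $t\equiv s_0 \pmod 2$.

\medskip\noindent{\it Step 5: The higher Selmer groups.}
Condition on $t$ and on $p_0,\ldots,p_t$. The remaining $n=N-t$ primes are independent and uniform, and any two of them are squares modulo each other, by quadratic reciprocity. Apply Proposition~\ref{selmer} to $E_t$ and the set $S_{t+1}\cup\cdots\cup S_N$. It presents $\Sel_{2^k}(E^d)$ as the kernel of a weakly alternating $n\times n$ matrix. Grouping the terms of $M_{pq}$ according to the set $J\cup\{p,q\}$ puts this matrix in the form \eqref{local}, with $\eps(p,q)=w_q(c_p)$.

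Let $t<i<j\le N$, and let $p\neq p'$ be primes of $S_i$. The class $c_p+c_{p'}$ is nonzero and is unramified outside $\Sigma_j$. By \eqref{regular}, the left side of \eqref{box} is therefore at most $\eta^2+1/|S_i|\le2\eta$. Theorem~\ref{grid} now shows that the conditional law of $\Sel_{2^k}(E^d)$ is within $\delta$ of $\PP_{n,k}$. The parity of $n$ is determined by $p_0$, and is different for its two values. Hence, by \eqref{limit}, the law of $\Sel_{2^k}(E^d)$ over all $d\in\mathcal D$ is within $O(\delta)$ of the law of $G[2^k]$, for $G$ drawn from $\PP$.

Finally, since $E(\Q)[2]=0$, we have $\Sel_{2^k}(E^d)=\Sel_{2^\infty}(E^d)[2^k]$. The cyclic factors of a symplectic group occur in pairs. So a group $G$ of the form \eqref{shape} with $r\le1$ and $2^{k-1}B=0$ is determined by $G[2^k]$ among all groups of that form. By our choice of $k$, the law of $\Sel_{2^\infty}(E^d)$ is within $O(\delta)$ of $\PP$.
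\end{proof}

\noindent{\bf Correction to the wording of the proof of Proposition~\ref{selmer}.} In the part headed {\it The kernel}, the statement proved by induction is \eqref{claim}. The opening sentence, that $u$ maps $R_j$ onto $(\Z/2^j)^I$, holds only for $j=1$ in general. Likewise, a class $a\in R_j$ lifts locally at $p\in I$ only when $w_p(a)=0$, as the computation there shows. Neither of the stronger assertions is used: the proof of \eqref{claim} lifts only Selmer classes, and the rest of the argument uses only \eqref{wMu} and \eqref{claim}.

\end{document}
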